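# Uniqueness for the plasma problem and for steady vortex patches in convex planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Temam's plasma problem has exactly one solution in every bounded convex planar domain, for all values of the parameters. We also prove that every such domain carries exactly one regular steady vortex patch of each area. Hence the maximizer of Turkington's kinetic energy is unique and convex. No smoothness or symmetry of the domain is assumed.

## 1. Introduction

Let $\Omega\subset\mathbb R^2=\mathbb C$ be a bounded convex domain, with first two Dirichlet eigenvalues $\lambda_1<\lambda_2$.

**The plasma problem.** Given $\lambda,I>0$, one seeks a function $v$ and a constant $\gamma$ with
$$-\Delta v=\lambda v_+\ \text{ in }\Omega,\qquad v=\gamma\ \text{ on }\partial\Omega,\qquad \lambda\int_\Omega v_+=I. \tag{P}$$
A free boundary is present exactly when $\lambda>\lambda_1$.

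Temam [T1, T2] proved existence for all $\lambda$ and uniqueness for $\lambda<\lambda_2$; see also Berestycki–Brezis [BB]. Schaeffer [S] showed in 1977 that uniqueness can fail in nonconvex domains. In convex domains, Acker [A] constructed solutions with a convex plasma region, and Cao, Yu and Zou [CYZ] proved uniqueness in the concentration regime $\lambda\to\infty$, also for powers $v_+^p$. For superlinear versions in balls see [BJWW]. To my knowledge, the intermediate range of $\lambda$ was open for general convex domains.

**Theorem 1.** *Let $p\ge1$ and $\lambda>0$, with $\lambda>\lambda_1$ if $p=1$. Then*
$$-\Delta u=\lambda(u-1)_+^p,\qquad u\in H^1_0(\Omega),$$
*has exactly one nonzero solution. It is nondegenerate, has Morse index one and a single critical point, and its level curves in $\Omega$ have positive curvature. In particular, (P) has exactly one solution for all $\lambda,I>0$.*

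**Vortex patches.** By a *steady patch* of area $A\in(0,|\Omega|)$ we mean a solution $(\psi,\gamma)\in H^1_0(\Omega)\times(0,\infty)$ of
$$-\Delta\psi=\mathbf 1_{\{\psi>\gamma\}},\qquad |\{\psi>\gamma\}|=A. \tag{V}$$
It is *regular* if $\nabla\psi\ne0$ on $\{\psi=\gamma\}$. The patch is not assumed connected.

Turkington [Tu] constructed steady patches in 1983 by maximizing the kinetic energy $\frac12\int\omega(-\Delta)^{-1}\omega$ over $0\le\omega\le1$ with $\int\omega=A$. Cao, Guo, Peng and Yan [CGPY] proved uniqueness in convex domains for small $A$.

The best previous result is due to Cao, Wang and Wang [CWW]. Their Theorem 1.1 states that in any bounded Jordan domain maximizers exist, and that each is a regular steady patch. For convex domains they show that there are finitely many maximizers. For smooth convex domains they obtain uniqueness when $A$ is near $0$ or $|\Omega|$.

**Theorem 2.** *For every $A\in(0,|\Omega|)$ there is exactly one regular steady patch of area $A$. Its stream function has a single critical point, and its level curves in $\Omega$ have positive curvature. Consequently, by [CWW, Theorem 1.1], the energy maximizer is unique and convex for every $A$.*

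We make no claim about non-maximizing solutions of (V) with a stagnation point on the free boundary.

**Method.** The key idea comes from the proof of Dancer's conjecture for $-\Delta u=u^p$ by Chen, Luo, Peng, Zhong and Zhou [CLPZZ]. They compare a solution with a solution on another domain that has the same Minkowski datum $u_\nu^2/2\kappa$, using a Hopf-type differential as in Mira [M]. Lemma 1 below, and the idea of approximating only near the boundary, also appear in the work of Bartolucci, Cosentino, Dutta and Thizy [BCDT] on the same equation.

In both papers the comparison family consists of the dilates of a ground state. Here scaling moves the boundary value, so that family is unavailable. We instead solve the Minkowski problem along a whole ray of data, and prove that the 1-jets of the solutions form a foliation. This foliation misses a segment, which contains the saddles between components of a disconnected plasma. We show that those saddles contribute to the index count with the favourable sign.

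## 2. Preliminaries

Fix $p\in\{0\}\cup[1,\infty)$. Put $f(s)=(s-1)_+^p$, meaning $\mathbf 1_{\{s>1\}}$ if $p=0$, and $F(s)=(s-1)_+^{p+1}/(p+1)$.

A *solution* is a pair $(\Omega,u)$ with $\Omega$ bounded and convex, $0\neq u\in H^1_0(\Omega)$ and $-\Delta u=f(u)$. If $p=0$ we also require $\nabla u\ne0$ on $\Gamma=\{u=1\}$. Both problems reduce to this form by scaling; for (V), take $u(x)=\psi(\sqrt\gamma\,x)/\gamma$.

The *plasma* is $\{u\ge1\}$. The *vacuum* is $\{0<u<1\}$, which is connected by the minimum principle. Set
$$m=\max u-1>0,\qquad E=\tfrac12|\nabla u|^2+F(u),\qquad Z=\{x\in\Omega:u\le1,\ \nabla u=0\}.$$

### Standard facts

We have $u\in H^2(\Omega)$ by [G, Theorem 3.2.1.2]. With $q=-u_\nu$, the Pohozaev identities are
$$\int_{\partial\Omega}q^2\nu\,ds=0,\qquad \int_{\partial\Omega}q^2\,x\cdot\nu\,ds=4\int_\Omega F(u). \tag{1}$$
Off $\Gamma$ the function $u$ is smooth. Near $\Gamma\setminus Z$ it is $C^{3,\alpha}$ up to $\Gamma$ from each side, with locally uniform bounds. This is Schauder theory, applied for $p\in\{0,1\}$ to a transmission problem. For $p=0$ the Hessian jumps by $-\nabla u\otimes\nabla u/|\nabla u|^2$ on entering the plasma.

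We use two classical local results.

* **Hartman–Wintner [HW].** Suppose $|\Delta\phi|\le C(|\phi|+|\nabla\phi|)$ and $\phi\not\equiv0$. Near any zero, $\phi$ and $\nabla\phi$ are asymptotic to a nonzero homogeneous harmonic polynomial and its gradient. So a *double zero*, meaning a point where $\phi=0$ and $\nabla\phi=0$, is an isolated critical point of negative index.
* **Similarity principle [V].** If $H$ is continuous and $|\bar\partial H|\le C|H|$, then $H=e^\sigma G$ with $G$ holomorphic and $\sigma$ Hölder continuous up to the boundary.

If $\Phi:\mathbb D\to\Omega$ is a Riemann map, then $u\circ\Phi$ extends harmonically across the circle, with nonzero gradient there. Together with Hartman–Wintner, this shows that **$Z$ is finite and $\nabla u$ has negative index at each point of $Z$.**

Suppose $\partial\Omega$ is smooth with curvature $\kappa>0$. We parametrize it by the normal $\nu=e^{i\theta}$, put $\tau=i\nu$, and write primes for $\partial_\theta$.

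**Lemma 1.** *For such $\Omega$, let $H\in C(\overline\Omega)$ satisfy $|\bar\partial H|\le C|H|$ and*
$$\nu^2H=a\eta+i(b\eta'+c\eta)\quad\text{on }\partial\Omega,$$
*where $\eta\in C^1$ and $a,b,c\in C^0$ are real, and $a,b>0$. Then $H\equiv0$.*

*Proof.* Assume $0\in\Omega$ and write $H=e^\sigma G_0$. On $\partial\Omega$ we have $\operatorname{Re}(\nu/z)>0$. So there is a holomorphic $g$, continuous on $\overline\Omega$, with $\operatorname{Im}g=\operatorname{Im}(\sigma+2\log(\nu/z))$ on $\partial\Omega$. Then $G=z^2e^gG_0$ vanishes at $0$ and is a positive multiple of $\nu^2H$ on $\partial\Omega$.

The curve $G(\partial\Omega)$ meets the positive imaginary axis only where $\eta=0$ and $\eta'>0$. There are at most countably many such points, and each is a crossing from left to right.

If $G\not\equiv0$, we can therefore pick $y>0$ with $iy\in G(\Omega)\setminus G(\partial\Omega)$. The crossings above $iy$ are finite in number and all clockwise, so the winding number about $iy$ is at most $0$. This contradicts the argument principle. ∎

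### Jacobi fields

Let $V=f'(u)$; for $p=0$ this is the measure $|\nabla u|^{-1}ds$ on $\Gamma$. Put $L=-\Delta-V$ and $Q_0(\phi)=\int|\nabla\phi|^2-\int V\phi^2$. Solutions of $L\phi=0$ are *Jacobi fields*. They are locally Lipschitz, and $C^2$ up to $\Gamma\setminus Z$ from each side.

Since $L(x\cdot\nabla u)=2f(u)$ and $L(u-1)=(1-p)f(u)$, the *translations* $e\cdot\nabla u$ and the function
$$w=u-1+\tfrac{p-1}2\,x\cdot\nabla u$$
are Jacobi fields.

If $\phi$ and $g>0$ are Jacobi fields, then $\operatorname{div}(g^2\nabla(\phi/g))=0$, so Hartman–Wintner applies to $\phi/g$. Taking $g$ to be a translation gives unique continuation across $\Gamma$ when $p=0$.

The determinant of the 1-jets of $u_{x_1},u_{x_2},\phi$ is
$$W[\phi]=\phi\det D^2u-Y\cdot\nabla\phi,\qquad Y=\operatorname{cof}(D^2u)\nabla u.$$
Let $\kappa$ also denote the curvature of the level curves. Then
$$Y\cdot\nabla u=-\kappa|\nabla u|^3,\qquad W[w]=(u-1)\det D^2u+\tfrac{p+1}2\kappa|\nabla u|^3. \tag{2}$$

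Across $\Gamma\setminus Z$, the gradient $\nabla\phi$ jumps only if $p=0$, and then by $-\phi\nabla u/|\nabla u|^2$. So $Y$ and $W[\phi]$ are continuous, and the notion of double zero does not depend on the side. The jump of $D^2\phi$ is linear in $\phi$ and its tangential derivative. Thus at a double zero, $D^2\phi$ is trace-free and has no jump.

The next lemma is a version of Lewy's theorem on Jacobians of harmonic maps.

**Lemma 2.** *Let solutions $u_j$ converge to a solution $u$ in $C^1_{\rm loc}$. Let $\phi_j\to\phi$ locally uniformly be corresponding Jacobi fields with $W[\phi_j]>0$. If $\phi$ is not a translation, then $W[\phi]>0$ at every interior point where $(\nabla u,\phi)\neq0$.*

*Proof.* Clearly $W[\phi]\ge0$. Suppose it vanishes at such a point. Then the three-dimensional span of $u_{x_1},u_{x_2},\phi$ contains some $\psi\not\equiv0$ with a double zero there, and some $g$ that is positive there.

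The quotient $\psi/g$ has an isolated critical point of negative index. The corresponding quotients $\psi_j/g_j$ converge in $C^1$ by elliptic estimates, so they have critical points too. At those points $W[\phi_j]=0$, a contradiction. ∎

### Boundary calculus

Call a solution *smooth* if $\partial\Omega$ is $C^\infty$ with $\kappa>0$. Let $h$ be the support function of $\Omega$, and let $\rho=h+h''=1/\kappa$. The *datum* of the solution is
$$k(\theta)=\tfrac12q^2\rho .$$
By (1) it is *balanced*: $\int k\nu\,d\theta=0$. Since $u$ is harmonic near the boundary and vanishes on it,
$$2\nu^2u_{zz}=u_{\nu\nu}-iu_{\nu\tau}=\kappa(q+iq'). \tag{3}$$

For $\phi$ harmonic near $\partial\Omega$, define
$$\dot h=\phi/q,\qquad \dot\rho=\dot h+\dot h'',\qquad \dot q=-\phi_\nu-\kappa q\dot h+\kappa q'\dot h',$$
$$\dot k=\tfrac12q^2\dot\rho+q\rho\dot q=\tfrac12(q^2\dot h')'-\tfrac12q^2\dot h-q\rho\phi_\nu. \tag{4}$$
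If $\phi$ is the derivative of a family of solutions, these are the derivatives of $h,\rho,q,k$. Indeed, the boundary point with normal $\nu$ moves with velocity $\dot h\nu+\dot h'\tau$. By (4) and bootstrapping, a Jacobi field with smooth $\dot k$ is smooth up to $\partial\Omega$.

From (3) we get, on $\partial\Omega$,
$$Y=\kappa q(q\nu-q'\tau),\qquad W[\phi]=\kappa q^2\dot q. \tag{5}$$
At a double zero on $\partial\Omega$ we have $\dot h=\dot h'=\dot q=0$. Hence $\kappa\dot h''=\dot k/k$, $\rho^2\phi_{\tau\tau}=q\dot h''$ and $\dot q'=-\rho\phi_{\nu\tau}+\kappa q'\dot h''$. At such a point, therefore,
$$2\nu^2\phi_{zz}=\phi_{\nu\nu}-i\phi_{\nu\tau}=\kappa\big[-(q+iq')\dot k/k+i\dot q'\big]. \tag{6}$$

Translations have $\dot\rho=\dot q=\dot k=0$. Conversely, a Jacobi field with $\dot\rho=\dot q=0$ has the Cauchy data of a translation, so it is one. The function $x\cdot\nabla u$ has $\dot h=-h$ and $\dot k=k$. Applying (4) also to $u-1$ gives
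$$\dot k_w=\tfrac12(q+q'')+\tfrac{p+3}2k. \tag{7}$$

On the space of $\phi\in H^1(\Omega)$ with trace in $H^1(\partial\Omega)$, define
$$Q(\phi)=Q_0(\phi)+\tfrac12\int q^2(\dot h'^2+\dot h^2)\,d\theta .$$
Green's formula and (4) give
$$Q(\phi,\psi)=\int_\Omega\psi\,L\phi-\int\dot k_\phi\,\dot h_\psi\,d\theta. \tag{8}$$

## 3. Good solutions

A smooth solution is *good* if:

* $Z=\emptyset$ and $W[w]>0$ on $\overline\Omega$;
* there is a Jacobi field $\zeta$ with $\dot k_\zeta=k$ and $W[\zeta]>0$ on $\overline\Omega$.

**Lemma 3.** *A good solution has one critical point, which is nondegenerate. Its level curves have positive curvature, and*
$$\tfrac12\min q^2\le E\le F(1+m). \tag{9}$$
*Radial solutions are good.*

*Proof.* By (2), $\det D^2u>0$ at every critical point. The indices sum to $1$, so there is exactly one.

Suppose $\kappa\le0$ at a noncritical point of the plasma. Then $\Delta u\le0$ forces $\det D^2u\le0$, contradicting $W[w]>0$. In the vacuum, $\kappa/|\nabla u|=\frac12\operatorname{Re}(u_{zz}/u_z^2)$ is harmonic with positive boundary values. So $\kappa>0$ everywhere. Now $\nabla E\cdot\nabla u=\kappa|\nabla u|^3\geq0$, and following gradient lines gives (9).

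For a radial solution, (2) gives $W[w]>0$ at the centre and in the closed vacuum. In the plasma put $v=u-1$. Then
$$r^2E=\frac2{p+1}\int_0^r v^{p+1}s\,ds>\frac{2}{p+1}\,v\,r|v_r|.$$
Since $v_{rr}=|v_r|/r-v^p$, this yields
$$W[w]=\frac{|v_r|}{r}\Big(\frac{p+1}2v_r^2-vv_{rr}\Big)>0.$$
By (7), a positive multiple of $w$ serves as $\zeta$. ∎

Write $d=\operatorname{diam}\Omega$, $S=\int_{\partial\Omega}q^2ds$ and $\ell=m^{(1-p)/2}$. Consider the condition
$$\int_{\partial\Omega}q^2|e\cdot\nu|\,ds\ge\delta S\quad\text{for all unit vectors }e. \tag{10}$$
For smooth solutions this is a condition on $k$, unchanged when $k$ is multiplied by a constant.

**Lemma 4.** *Let a solution satisfy $E\le F(1+m)$. Assume either (10), or that $\Omega$ contains a disc of radius $\delta d$. Then, with constants depending only on $p$ and $\delta$:*

1. *The plasma contains a disc of radius $\ell/4$, and $\int f(u)\ge cm$.*
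2. *$d\le C\ell e^{C/m}$ and $\;cm^{(p+3)/2}e^{-C/m}\le S\le Cm^{(p+3)/2}$.*
3. *If the solution is smooth, $k\ge\delta S$ and $m\ge\delta$, then $q\asymp m^{(p+1)/2}$.*

*Proof.* Let $x_0$ be a maximum point and $r=\operatorname{dist}(x_0,\partial\Omega)$. Since $|\nabla u|\le\sqrt2\,m/\ell$, we have $u\ge1+m/2$ on $B=B(x_0,\ell/4)$. This gives part 1.

By the mean value property, $u\ge cm\,G(\cdot,x_0)$ outside $B$, where $G$ is the Green function. Evaluating on $\partial B$ gives $r\le C\ell e^{C/m}$. By convexity, $\partial\Omega\cap B(x_0,2r)$ has harmonic measure at least $c$ from $x_0$, and length at most $4\pi r$. Cauchy–Schwarz then gives $S\ge cm^2/r$.

Place the origin at the midpoint of a diameter if (10) holds, and at the centre of the given disc otherwise. By (1),
$$\tfrac12\delta Sd\le4\int F(u)\le4m\int_{\partial\Omega}q\,ds\le4m(\pi dS)^{1/2}.$$
So $Sd\le Cm^2$. Hence $d\le Cr$ and $S\asymp m^2/d$, which gives part 2.

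In part 3 we have $d\asymp\ell$ and $\rho=2k/q^2\ge c\ell$. So $\Omega$ has interior tangent discs of radius $c\ell$. Harnack's inequality and Hopf's barrier give $-G_\nu\ge c/\ell$, and thus $q\ge cm/\ell$. ∎

## 4. The Minkowski problem

We first describe the solutions near a smooth solution with $Z=\emptyset$. Normalize translations by requiring $h\perp\cos\theta,\sin\theta$. We introduce sources $\omega_\xi$, and let $U$ be the Green potential of $\omega_\xi$ in the domain with support function $h\in C^{3,\alpha}$.

* If $p\ge1$, fix a smooth neighbourhood $D\Subset\Omega$ of the plasma. For $\xi\in C^1(\overline D)$ near $u$, put $\omega_\xi=f(\xi)\mathbf 1_D$ and $\mathcal E=\xi-U|_D$. The map $\xi\mapsto\omega_\xi\in L^4$ is $C^1$; for $p=1$ this holds because $\{\xi=1\}$ is a null set.
* If $p=0$, let $\Gamma_\xi$ be the normal graph of a small $\xi\in C^{2,\alpha}(\Gamma)$. Let $\omega_\xi$ be the indicator of the region it bounds, and put $\mathcal E=1-U|_{\Gamma_\xi}$. After straightening $\Gamma_\xi$, the function $U$ solves a transmission problem that depends smoothly on $\xi$.

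The zeros of $\mathcal E$ are exactly the nearby solutions. Elements of $\ker D\mathcal E$ correspond to Jacobi fields.

Let $\Pi$ remove the first Fourier modes, and let $\mathcal F(h,\xi)=(\mathcal E,\Pi k)$, with $k\in C^{1,\alpha}$ computed from $U$. This map is $C^1$. Up to a compact operator, its derivative is
$$(\dot h,\dot\xi)\mapsto\big(c\,\dot\xi,\ \tfrac12\Pi(q^2\dot h'')\big),$$
with $c=1$ or $c=|\nabla u|$. So $D\mathcal F$ is Fredholm of index zero. The projection loses nothing: $k$ is balanced when $\mathcal E=0$, and by (8) so is $\dot k$ for any Jacobi field.

**Lemma 5 (openness).** *At a good solution, every Jacobi field with $\dot k=0$ is a translation. Hence every nearby smooth balanced datum belongs to a locally unique solution. This solution is good and depends in a $C^1$ way on the datum.*

*Proof.* Let $\dot k_\phi=0$. Since $W[\zeta]>0$, for each $x\in\overline\Omega$ there are unique $e(x)\in\mathbb R^2$ and $\eta(x)\in\mathbb R$ such that the Jacobi field
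$$\psi^x=\phi-e(x)\cdot\nabla u-\eta(x)\zeta$$
has a double zero at $x$. The function $H(x)=\psi^x_{zz}(x)$ is continuous.

Off $\Gamma$, differentiating the double-zero conditions gives $|\nabla e|+|\nabla\eta|\le C|H|$. Also $\nabla\Delta\psi^x=-\nabla(V\psi^x)$ vanishes at $x$. Hence $|\bar\partial H|\le C|H|$ off $\Gamma$. By continuity of $H$, this holds across $\Gamma$ in the sense of distributions.

On $\partial\Omega$ we have $\eta=\dot q_\phi/\dot q_\zeta$, where $\dot q_\zeta>0$ by (5). At $x$, the field $\psi^x$ has $\dot k=-\eta k$ and $\dot q'=\dot q_\zeta\eta'$. So (6) gives
$$2\nu^2H=\kappa\big[q\eta+i(\dot q_\zeta\eta'+q'\eta)\big].$$
By Lemma 1, $\eta=0$ on $\partial\Omega$. Thus $\dot q_\phi=\dot\rho_\phi=0$, and $\phi$ is a translation.

So $D\mathcal F$ is invertible and the inverse function theorem applies. The new boundaries are smooth, by bootstrapping in $\rho=2k/q^2$. Finally, $\zeta$ is given by $D\mathcal F^{-1}(0,k)$ up to a translation, so $W[w]$ and $W[\zeta]$ vary continuously. ∎

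**Lemma 6 (closedness).** *If the data of a sequence of good solutions converge in $C^\infty$ to some $k>0$, then a subsequence converges to a good solution.*

*Proof.* By Lemma 4, the quantities $m,d,q,\rho$ are bounded above and below. The solutions are uniformly Lipschitz, hence harmonic in a uniform boundary strip. Boundary estimates and $\rho=2k/q^2$ then bound all derivatives of $h$. By (9), $|\nabla u_j|\ge c$ on $\{u_j\le1\}$.

A subsequence therefore converges, in the coordinates above, to a smooth solution with $Z=\emptyset$. By (2) and (3), $W[w]>0$ on $\partial\Omega$. Lemma 2 gives $W[w]>0$ inside. So the limit has a single critical point $x_0$, and it is nondegenerate.

Normalize the tangent vectors $(\dot h_j,\dot\xi_j)$ of the fields $\zeta_j$ to have norm one, with $\dot h_j\perp\cos\theta,\sin\theta$. Their images under $D\mathcal F$ are $(0,\sigma_jk_j)$, with $\sigma_j>0$ bounded. As $D\mathcal F$ is Fredholm, a subsequence of these vectors converges. The limit $\zeta$ is not a translation, and
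$$W[\zeta]\ge0,\qquad \dot q_\zeta\ge0,\qquad \dot k_\zeta=\sigma k\quad\text{for some }\sigma\ge0.$$

*Step 1: $\sigma>0$.* Suppose $\sigma=0$. Then $\dot\rho_\zeta=-2\rho\dot q_\zeta/q\le0$. Since $k$ is positive and balanced, $k=\bar h+\bar h''$ for a positive support function $\bar h$. The symmetry of (8), together with (7), gives
$$0=\int\dot k_w\,\dot h_\zeta\,d\theta=\tfrac12\int\big(q+(p+3)\bar h\big)\dot\rho_\zeta\,d\theta .$$
Hence $\dot\rho_\zeta=\dot q_\zeta=0$, so $\zeta$ is a translation. This is a contradiction.

*Step 2: $W[\zeta]>0$ on $\partial\Omega$.* At a zero of $\dot q_\zeta$ we also have $\dot q_\zeta'=0$. After subtracting a translation, $\zeta$ has a double zero there. By (5) and (6),
$$\partial_\nu W[\zeta]=-D^2\zeta(Y,\nu)=\sigma\kappa^2q(q^2+q'^2)>0.$$
This makes $W[\zeta]$ negative just inside $\Omega$, which is impossible.

*Step 3: $W[\zeta]>0$ in $\Omega$.* By Lemma 2, it suffices to show $\zeta(x_0)\ne0$. Otherwise subtract a translation to get a double zero at $x_0$, with leading harmonic polynomial $P$ of degree $j\ge2$. Since $Y=\det D^2u(x_0)\,(x-x_0)+o(|x-x_0|)$,
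$$W[\zeta]=(1-j)\det D^2u(x_0)\,P+o(|x-x_0|^j).$$
This changes sign, again a contradiction. ∎

**Proposition 7.** *For every smooth positive balanced $k$ there is a $C^1$ family of good solutions $(\Omega_t,v_t)$, $t>0$, with data $tk$. Each member $(\Omega,u)$ of this family satisfies*
$$Q_0(\phi)\ge0\quad\text{for all }\phi\in H^1_0(\Omega)\text{ with }\int f(u)\phi=0. \tag{$*$}$$

*Proof.* Start from a radial solution with small $m$. By Lemmas 5 and 6, we can continue it along the segment from its datum to $k$, and then along the ray $tk$.

The form $Q$ is a compact perturbation of a coercive form and varies continuously along these paths. By (8) and Lemma 5, its kernel always has dimension two. So its index is constant.

We bound the index at the radial solution, on a disc of radius $R$.

* In the first Fourier mode, $Q$ has a null function with profile $-u_r>0$. So $Q\ge0$ in that mode, and hence in all higher modes.
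* In the radial mode, $W[w]>0$ forces $w_r<0$ at every zero of $w$. For small $m$ we have $w(0)>0>w(R)$ and $w_r(R)=u_r(R)<0$. Thus $w$ vanishes on exactly one circle. For radial $\phi$ vanishing on that circle,
$$Q(\phi)\ge\int_\Omega w^2|\nabla(\phi/w)|^2+\int_{\partial\Omega}\phi^2w_\nu/w\,ds\ge0 .$$

So $Q$ has index at most one along the paths.

Now let $\psi=x\cdot\nabla u$. By (8) and (1),
$$Q(\psi)=-4\int F(u)+\int kh\,d\theta=-2\int F(u)<0.$$
Hence $Q\ge0$ on the $Q$-orthogonal complement of $\psi$. For $\phi\in H^1_0$ we have $Q(\psi,\phi)=2\int f(u)\phi$, and $(*)$ follows. ∎

## 5. Comparison with an arbitrary solution

Let
$$\mathcal J=\big([0,\infty)\times\mathbb R^2\big)\setminus\big([0,1]\times\{0\}\big).$$
This is the set of $(a,b)$ with $a\ge0$ and $\frac12|b|^2+F(a)>0$.

**Lemma 8.** *The map $(t,y)\mapsto(v_t(y),\nabla v_t(y))$ is a homeomorphism from $\{t>0,\ y\in\overline{\Omega_t}\}$ onto $\mathcal J$.*

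*Proof.* On each side of the free boundary the map is $C^1$, with Jacobian $\pm W[\partial_tv_t]=\pm W[\zeta]/t\neq0$. It sends the two sides to $\{a\ge1\}$ and $\{a\le1\}$, and the boundary to $\{a=0\}$. So it is a local homeomorphism.

By (9) and Lemma 4, $E\to0$ uniformly as $t\to0$, and $E\to\infty$ uniformly as $t\to\infty$. So the map is proper, hence a covering. Its domain is connected and $\mathcal J$ is simply connected. ∎

Define $t(a,b)$ and $N(a,b)=(v_t)_{zz}(y)$ by inverting this map. Off $\{a=1\}$ they are $C^1$, and $\partial_bN$ is bounded on compact subsets of $\mathcal J$. For any function $u$ with 1-jets in $\mathcal J$, put
$$t(x)=t(u,\nabla u),\qquad H=u_{zz}-N(u,\nabla u).$$

Suppose $-\Delta u=f(u)$ near $x$. Let $v$ be the translate of $v_{t(x)}$ that has the same 1-jet as $u$ at $x$. Then $T=D^2(u-v)(x)$ is trace-free, and $TX=2\overline{HX}$ for $X\in\mathbb C$. The jumps of the two Hessians cancel, so $H$ is continuous across $\Gamma$.

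Off $\Gamma$, differentiate the identity
$$H=(u-v)_{zz}-\big[N(u,\nabla u)-N(v,\nabla v)\big]$$
at $x$, using $\nabla\Delta(u-v)(x)=0$. This gives
$$|\bar\partial H|\le C\,|\partial_bN|\,|H|. \tag{11}$$
Cramer's rule gives $W\,dt=\det D^2v\,da-Y\cdot db$, where $W=W[\partial_tv_t]$ and $Y$ are computed for $v$. Hence
$$\nabla t=-TY/W=-2\overline{HY}/W. \tag{12}$$

The next estimate lets us treat domains with corners and flat sides.

**Lemma 9.** *If $k$ satisfies (10), then on compact subsets of $(0,1)\times(\mathbb R^2\setminus\{0\})$ the $C^1$ norm of $N$ is bounded in terms of $p$, $\delta$ and the subset.*

*Proof.* Let $v=v_t$ have 1-jet $(a,b)$ at $y$. By (9), $m\ge c$. By Lemma 4, the convex plasma $K$ then contains a disc of radius $cd$. Let $\varrho$ be the distance from $y$ to $K\cup\partial\Omega_t$.

We claim that $\varrho\ge c$. Otherwise rescale a sequence of counterexamples so that $B(y,\varrho)$ becomes the unit disc $B$. The gradients at the centre tend to $0$. They have no zeros in $B$, so by Hurwitz's theorem the functions tend to a constant in $(0,1)$.

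Pass to local limits $K_\infty\subset\overline{\Omega_\infty}$ of the convex sets. If $K_\infty$ is nonempty, it has interior points. Some $x_*\in\partial B$ lies in $K_\infty$ or in $\partial\Omega_\infty$. It cannot lie in both, since $K_\infty$ would then be contained in the tangent line to $B$ at $x_*$.

So near $x_*$ only one of the two boundaries is present. By Beurling's estimate, the limit function tends to $0$ or $1$ at $x_*$. This contradiction proves the claim.

Now write $\dot v=\partial_tv_t$ and $\beta=v_z$. In $B(y,\varrho)$, the holomorphic function $g=v_{zz}/v_z^2$ has positive real part. Moreover
$$\omega=2\operatorname{Re}(v_z\dot v_z/v_{zz})-\dot v=W[\dot v]/|\det D^2v|$$
is positive and harmonic there. So $|N|$, $|g_z/g|$ and $|\omega_z/\omega|$ are bounded at $y$. Hence so is $v_{zzz}/v_{zz}=g_z/g+2N/\beta$.

Eliminating $dz$ from the differentials of $a$, $\beta$ and $N$ gives
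$$\omega\,dt=2\operatorname{Re}(\beta\,d\beta/N)-da,\qquad dN=\frac{v_{zzz}}{v_{zz}}\,d\beta+\frac N\beta\,\omega_z\,dt .$$
Substituting the first formula into the second bounds $dN$. ∎

**Proposition 10.** *Every solution $(\Omega,u)$ is a limit of translates of solutions from Proposition 7. It satisfies $Z=\emptyset$, $E\le F(1+m)$ and $(*)$. It has one critical point, and its level curves in $\Omega$ have positive curvature.*

*Proof.* **Step 1: smooth approximate data.** Let $\Phi:\mathbb D\to\Omega$ be a Riemann map and $U=u\circ\Phi$. Choose $r_0<1$ so that $U<1$ and $U_r<0$ on $r_0\le|z|\le1$. Put $R=\Phi(\{r_0<|z|<1\})$.

Let $\Phi_n(z)=\Phi((1-\frac1n)z)$. By Study's theorem, $\Omega_n=\Phi_n(\mathbb D)$ has a smooth boundary of positive curvature. For $B$ harmonic near the unit circle and zero on it, the integral $\int q^2\nu\,ds$ of $B\circ\Phi_n^{-1}$ equals
$$\mathcal P_n(B)=\int_{|z|=1}B_r^2\;z\big/\overline{\Phi_n'}\;|dz| .$$
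By convexity $1/\Phi'$ is bounded. So $\mathcal P_n\to\mathcal P_\infty$ by dominated convergence, and $\mathcal P_\infty(U)=0$ by (1).

The vectors $z/\overline{\Phi'}=\nu/|\Phi'|$ do not lie almost everywhere on one line. So there are harmonic functions $g_1,g_2$ on $\mathbb C\setminus\{0\}$, zero on the circle, such that the vectors $D\mathcal P_\infty(U)g_j$ are independent. By the implicit function theorem there are
$$B_n=U+c_{1n}g_1+c_{2n}g_2,\qquad c_{jn}\to0,\qquad \mathcal P_n(B_n)=0 .$$

The harmonic functions $u_n=B_n\circ\Phi_n^{-1}$ converge to $u$ in $C^\infty_{\rm loc}(R)$. Their data $k_n$ on $\partial\Omega_n$ are smooth, positive and balanced. By dominated convergence again, they satisfy (10) with a fixed $\delta$. Let $N_n$ be the function $N$ built from the family with data $tk_n$.

**Step 2: the index argument.** Fix a closed collar $K=\Phi(\{r_1\le|z|\le r_2\})\subset R$. Using a fixed cutoff in $K$, define $\tilde u_n$ on $\overline{\Omega_n}$ to equal $u$ inside the collar and $u_n$ outside it. For large $n$, put
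$$H=(\tilde u_n)_{zz}-N_n(\tilde u_n,\nabla\tilde u_n)\quad\text{on }\overline{\Omega_n}\setminus Z.$$
We claim that $H$ has a zero in $K$. Suppose not. Then $|\bar\partial H|\le C|H|$ holds trivially on $K$, and by (11) it holds locally on the rest of $\overline{\Omega_n}\setminus Z$.

*The boundary.* At the point of $\partial\Omega_n$ with normal angle $\theta$, the parameter $t=t(\theta)$ is determined by $q_t(\theta)=q(\theta)$. Here $q_t$ belongs to $v_t$ and $q$ to $u_n$. The data are $tk_n$ and $k_n$, so $\kappa_t=\kappa/t$. Also $q'=\partial_\theta q_t+(\partial_tq_t)\,t'$. With $\eta=t-1$, formula (3) gives
$$2\nu^2H=\frac\kappa t\Big[q\eta+i\big((\partial_tq_t)\,\eta'+q'\eta\big)\Big].$$
Since $\partial_tq_t>0$ by (5), this is the boundary condition of Lemma 1.

*The points of $Z$.* Let $z_0\in Z$. By Lemma 8 and (9), $t(x)\to0$ as $x\to z_0$. So $t$ is not constant near $z_0$. By (12) and the similarity principle, the zeros of $H$ are isolated in a punctured disc about $z_0$.

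Choose a small level of $t$ that avoids these zeros. It is a regular level and separates $z_0$ from the rim of the disc. So it contains a $C^1$ Jordan curve around $z_0$.

Along this curve $\nabla t$ winds once. Also $Y$ winds as $\nabla u$ does, because $Y\cdot\nabla u<0$ by (2). By (12), the winding number of $H$ is therefore
$$j=-1-\operatorname{ind}(\nabla u,z_0)\ge0 .$$
Near the curve write $H=(z-z_0)^je^\sigma$. Inside the curve, replace $H$ by $(z-z_0)^je^{\chi\sigma}$, where $\chi$ is a cutoff equal to $1$ near the curve.

After doing this at each point of $Z$, we have a nonzero function that satisfies all hypotheses of Lemma 1. This contradiction proves the claim.

**Step 3: passage to the limit.** By Lemma 9, a subsequence of $N_n$ converges locally uniformly on $(0,1)\times(\mathbb R^2\setminus\{0\})$ to a locally Lipschitz function $N_\infty$. By (11), the function
$$H_\infty=u_{zz}-N_\infty(u,\nabla u)$$
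satisfies $|\bar\partial H_\infty|\le C|H_\infty|$ locally in $R$. By Step 2, it has a zero in every collar. Its zeros are thus not isolated, so $H_\infty\equiv0$.

Fix $x_1\in R$. Let $v^n$ be the translated member of the $n$-th family with the same 1-jet as $u$ at $x_1$. In its vacuum it solves
$$dv=2\operatorname{Re}(v_z\,dz),\qquad dv_z=N_n(v,\nabla v)\,dz,$$
and $u$ solves the limiting system in $R$. Apply Gronwall's lemma along paths from $x_1$. It shows that each compact subset of $R$ eventually lies in the vacuum of $v^n$, and that $v^n\to u$ in $C^1_{\rm loc}(R)$.

The plasma of $v^n$ is connected. Computing the flux through a loop in $R$ therefore gives $\int f(v^n)\to\int f(u)$. By Lemma 4 and (9), the numbers $\max v^n-1$ are bounded above and below, and the domains are bounded.

Extend $v^n$ by zero. A subsequence converges uniformly, and in $C^1_{\rm loc}$ on a convex limit domain, to a function $v$. This function is superharmonic in that domain, has convex superlevel sets, and is harmonic where $0<v<1$. By analytic continuation, $v=u$ on the vacuum of $u$. So the limit domain is $\Omega$.

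If $p\ge1$, unique continuation gives $v=u$. If $p=0$, the minimum principle shows that $\{v\ge1\}=\{u\ge1\}$, and that $v>1$ in the interior of this convex set. So $f(v^n)\to f(u)$ almost everywhere, and again $v=u$.

**Step 4: properties of $u$.** Convexity of the superlevel sets and the bound on $E$ pass to the limit. Critical points of negative index would persist for $v^n$, so $Z=\emptyset$.

It follows that $f'(v^n)\to f'(u)$ weakly as measures. So $(*)$ passes to the limit: take $\phi\in C_c^\infty$, and restore the constraint with a small multiple of a fixed bump function.

By (2), $W[w]$ does not vanish identically in the vacuum. Lemma 2 then gives $W[w]>0$ in $\Omega$. The remaining assertions follow as in Lemma 3, using the strong minimum principle for $\kappa/|\nabla u|$ in the vacuum. ∎

## 6. Proofs of the theorems

The next lemma adapts Lin's nodal argument [L]; see [BF] for nonsmooth domains.

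**Lemma 11.** *For any solution, if $\phi\in H^1_0(\Omega)$, $L\phi=0$ and $\int f(u)\phi=0$, then $\phi=0$.*

*Proof.* Suppose $\phi\ne0$. By $(*)$, the second eigenvalue of $L$ is nonnegative. So $\phi$ has at most two nodal domains, by Courant's theorem.

By reflection, $\partial_r(\phi\circ\Phi)$ is real analytic on the unit circle, and it is not identically zero. By the Jordan curve theorem it changes sign at most twice. The same then holds for $\phi_\nu$, which is nonzero almost everywhere.

For $X=e+cx$ we have $L(X\cdot\nabla u)=2cf(u)$. Green's formula gives
$$\int_{\partial\Omega}\phi_\nu\,q\,X\cdot\nu\,ds=0 .$$
If $\phi_\nu$ has one sign, take $X=x-x_0$ with $x_0\in\Omega$. Otherwise take supporting lines at the two points where the sign changes.

* If the lines meet in one point $x_0$, take $X=x-x_0$.
* If they coincide, take $X=x-x_0$ with $x_0$ one of the two points.
* If they are parallel and distinct, take $X$ constant and parallel to them.

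In each case $\phi_\nu\,X\cdot\nu$ has one sign and is nonzero on a set of positive length. This is a contradiction. ∎

In both proofs below we deform $\Omega$ to a disc $B\supset\Omega$ through the convex domains $\Omega^s=(1-s)\Omega+sB$, $0\le s\le1$. The regular parts of their Green functions vary continuously on compact sets. So the map $\mathcal E$ of Section 4 and its $\xi$-derivative are continuous in $s$. By the implicit function theorem, a nondegenerate solution continues locally uniquely in $s$.

**Proof of Theorem 1.** Scale so that $\lambda=1$.

*Nondegeneracy.* For any solution,
$$Q_0\big((u-1)_+\big)=(1-p)\int(u-1)_+^{p+1}\le0.$$
This test function has compact support, so it is not a first eigenfunction of $L$. Hence the first eigenfunction $\phi_1$ has $Q_0(\phi_1)<0$.

Let $\phi\in H^1_0$ solve $L\phi=0$. If $\int f(u)\phi\neq0$, then some $\phi_1+c\phi$ violates $(*)$. So $\int f(u)\phi=0$, and $\phi=0$ by Lemma 11. Thus every solution is nondegenerate, and by $(*)$ its Morse index is one.

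*Compactness.* For solutions on the domains $\Omega^s$, the bound $1\le\max u\le Cm^p$ gives $m\ge c$.

If $p>1$, Lemma 4 gives $d\le C\ell$, so $m\le C$. If $p=1$ and $m\to\infty$, the functions $u/m$ are uniformly Lipschitz. A subsequence would converge to a positive Dirichlet eigenfunction of some $\Omega^s$, with eigenvalue $1$. This contradicts $\lambda_1(\Omega^s)\le\lambda_1(\Omega)<1$.

So the set of solutions is compact. Their number is therefore finite and independent of $s$.

*The disc.* On $B$ the angular derivative of $u$ vanishes by Lemma 11, so $u$ is radial. Let $v_*$ be the radial solution of $-\Delta v=v_+^p$ with $v_*(0)=1$. Beyond its zero $r_*$ it equals $-\mu\log(r/r_*)$ for some $\mu>0$. Then $u=1+mv_*(r/\ell)$, which vanishes at the radius
$$r_*\,m^{(1-p)/2}e^{1/(\mu m)} .$$
This radius is strictly decreasing in $m$. Its range is $(0,\infty)$ if $p>1$, and $(r_*,\infty)$ if $p=1$. In the latter case $\lambda_1(B)<1$ means exactly that the radius of $B$ exceeds $r_*$. So there is exactly one solution.

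*Problem (P).* If $\lambda>\lambda_1$, testing with the first Dirichlet eigenfunction shows that $\gamma<0$. Then $u=1+v/|\gamma|$ must be the solution just found for $p=1$, and $I$ determines $\gamma$. If $\lambda\le\lambda_1$, then $v>0$, and (P) is the classical uniquely solvable linear problem. ∎

**Proof of Theorem 2.** Take $p=0$. The unknowns are now $(\xi,\gamma)$. The equations say that the potential equals $\gamma$ on $\Gamma_\xi$ and that the enclosed area is $A$. The linearization is Fredholm of index zero.

*Nondegeneracy.* Scale a given regular patch so that $\gamma=1$. An element of the kernel gives $\phi\in H^1_0$ and $\dot\gamma\in\mathbb R$ with
$$|\nabla u|\,\dot\xi=\phi-\dot\gamma,\qquad -\Delta\phi=V(\phi-\dot\gamma),\qquad \int V(\phi-\dot\gamma)=0.$$
Since $u=1$ on the support of $V$,
$$\int f(u)\phi=\int uV(\phi-\dot\gamma)=0,\qquad Q_0(\phi)=-\dot\gamma^2\int V .$$
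So $(*)$ forces $\dot\gamma=0$, and Lemma 11 gives $\phi=0$. Every regular patch is therefore nondegenerate.

*Compactness.* By Proposition 10, regular patches are convex. A sequence of them in domains $\Omega^{s_j}$ has a subsequence converging to a convex set $D\subset\Omega^s$ of area $A$. The potential $\psi$ of $D$ equals a constant $\gamma$ on $\partial D$.

Since $A<|\Omega^s|$, we have $\gamma>0$. By the maximum principle, $\{\psi>\gamma\}$ is the interior of $D$, and $\{\psi=\gamma\}=\partial D$. Hopf's lemma in exterior tangent discs of $D$ gives $\nabla\psi\neq0$ on $\partial D$. So the limit is a regular patch, and the free boundaries converge smoothly.

The number of regular patches of area $A$ is therefore independent of $s$. On the disc $B$, Lemma 11 shows that $\psi$ is radial. So the only regular patch there is the concentric disc of area $A$. ∎
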